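\documentclass[12pt, leqno]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bS{{\mathbb S}}
\newcommand\bZ{{\mathbb Z}}

\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cI{{\mathcal I}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\cV{{\mathcal V}}
\newcommand\fB{{\mathfrak B}}

\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
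\DeclareMathOperator{\Mer}{Mer}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\rep}{rep}

\numberwithin{equation}{subsection}

\title[Homological dimension of coherent sheaves]
{Homological dimension of categories of coherent sheaves
on compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that the abelian category of coherent sheaves on a compact
complex manifold can have infinite homological dimension. More generally,
the Yoneda extension groups between finite-dimensional representations
of any finitely presented group embed in those between coherent sheaves
on some compact complex manifold of dimension $6$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:int}

Let $X$ be a compact connected complex manifold of dimension $n$, and
$\Coh(X)$ the abelian category of coherent analytic sheaves on $X$.
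The Yoneda extension groups $\Ext^i_{\Coh(X)}(\cF,\cG)$ map to the groups
$\Ext^i_{\cO_X}(\cF,\cG)$ computed among all $\cO_X$-modules, which are
finite-dimensional and vanish for $i > n$. For projective $X$, the two
kinds of extension groups agree, as a consequence of \cite{Serre}. Then the
homological dimension $\hd(\Coh(X))$, that is, the supremum of the degrees
of the non-zero Yoneda groups, equals $n$. Bondal and Van den Bergh proved
the same comparison for every compact surface (see \cite[Prop.~5.2.1]{BV}).

In higher dimensions, coherent sheaves need not have locally free
resolutions (see \cite{Voisin}), and $\Coh(X)$ has been described only for
special non-algebraic manifolds, such as generic tori (see \cite{Verbitsky}).
To our knowledge, it has remained open whether $\hd(\Coh(X))$ is always
finite, and whether the Yoneda groups are always finite-dimensional.
These two properties are much weaker than the above comparison.

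We show here that both of them fail. Given a group $\Gamma$, let
$\rep(\Gamma)$ be the category of its finite-dimensional complex
representations. A homomorphism $\pi_1(X) \to \Gamma$ associates with each
$V \in \rep(\Gamma)$ a flat holomorphic vector bundle $\cE_V$, and this
defines an exact functor $\rep(\Gamma) \to \Coh(X)$.

\begin{thm}
Let $n \geq 6$ be an integer.

\begin{enumerate}

\item[{\rm (i)}] For any finitely presented group $\Gamma$, there exist
a compact connected complex manifold $X$ of dimension $n$ and an
epimorphism $\pi_1(X) \to \Gamma$ such that the map
\[ \Ext^i_{\rep(\Gamma)}(V,W) \longrightarrow
\Ext^i_{\Coh(X)}(\cE_V,\cE_W) \]
is injective for all $V,W \in \rep(\Gamma)$ and all $i \geq 0$.

\item[{\rm (ii)}] There exists a compact connected complex manifold $X$
of dimension $n$ such that $\Ext^i_{\Coh(X)}(\cO_X,\cO_X)$ has uncountable
dimension for every $i \geq 3$. In particular, $\hd(\Coh(X)) = \infty$.

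\item[{\rm (iii)}] In {\rm (ii)}, one may choose $X$ so that
$\hd(\Coh(X')) = \infty$ for every compact complex manifold $X'$
bimeromorphic to $X$.

\end{enumerate}

\end{thm}

For $X$ as in (ii), the derived category $D^b(\Coh(X))$ has
infinite-dimensional spaces of morphisms. So it admits no faithful
$\bC$-linear functor to the bounded derived category of $\cO_X$-modules
with coherent cohomology. The bound $i \geq 3$ is optimal. We do not know
whether $\hd(\Coh(X))$ can be infinite when $3 \leq n \leq 5$, or when $X$
is K\"ahler; see Remark \ref{rem:final}.

To prove that a Yoneda class of large degree is non-zero, we use an exact
functor from $\Coh(X)$ to a category in which that class can be computed.
Our functor factors through the quotient $\Mer(X)$ of $\Coh(X)$ by the
torsion sheaves. For $n = 6$, we take for $X$ the twistor space of a
conformally flat manifold $M$ of real dimension $6$. It is a bundle over
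$M$ with fiber $\bP^3$, locally modelled on a quadric $Y \subset \bP^7$.
An extension theorem of Siu implies that, for every coherent sheaf, the
meromorphic sections defined near the fibers form a local system of vector
spaces over the function field $L$ of $Y$. Taking monodromy yields an
exact functor
\begin{equation}\label{eqn:Phi}
\Phi : \Mer(X) \longrightarrow \rep_L(\Gamma)
\quad \text{with} \quad \Phi(\cE_V) \cong L \otimes_{\bC} V,
\end{equation}
provided that $M$ retracts onto a polyhedron with fundamental group
$\Gamma$.

Twistor spaces of $4$-manifolds were used by Taubes in \cite{Taubes} to
realize all finitely presented groups as fundamental groups of compact
complex threefolds. Our construction of $M$ adapts a method of Kapovich in
dimension $4$ (see \cite{Kapovich}), which is a conformal version of the
reflection trick of Davis (see \cite{Davis}). The passage from $\Mer(X')$
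to $\Coh(X')$ in (iii) uses an inequality of Brion for the homological
dimension of a quotient category (see \cite{Brion}).

Section \ref{sec:prel} collects the facts that we need on extension groups
in $\Mer(X)$ and in $\rep(\Gamma)$, including a computation for a metabelian
group of Baumslag (Proposition \ref{prop:baumslag}). In Section
\ref{sec:twistor}, we construct the manifold $M$
(Proposition \ref{prop:mobius}), study coherent sheaves near a twistor
fiber (Proposition \ref{prop:local}), and obtain the functor
(\ref{eqn:Phi}) (Theorem \ref{thm:monodromy}). The main theorem is deduced
at the end of that section.

\section{Preliminaries on extension groups}
\label{sec:prel}

\subsection{Yoneda extensions}
\label{subsec:yoneda}

Let $\cA$ be an essentially small abelian category. For $i \geq 1$, the
group $\Ext^i_{\cA}(E,F)$ consists of the classes of \emph{$i$-extensions},
that is, of exact sequences
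\[ 0 \longrightarrow F \longrightarrow E_i \longrightarrow \cdots
\longrightarrow E_1 \longrightarrow E \longrightarrow 0. \]
An $i$-extension has class zero if and only if it is linked to the trivial
$i$-extension by a finite chain of morphisms of complexes, going in either
direction and equal to the identity on $E$ and $F$. We call such a chain
a \emph{trivialization}; it is a finite commutative diagram with exact rows.
Every exact functor induces maps on extension groups, compatibly with
Yoneda products.

We will use the following result, which is \cite[Prop.~2.16]{Brion} applied
to the opposite category:

\begin{proposition}\label{prop:lifting}
Let $\cA$ be a noetherian abelian category and $\cB$ a Serre subcategory.
Assume that for every monomorphism $E \to F$ with $E \in \cB$, there is
an epimorphism $F \to F'$ with $F' \in \cB$ such that the composition
$E \to F'$ is a monomorphism. Then $\hd(\cA) \geq \hd(\cA/\cB)$.
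\end{proposition}

\subsection{Coherent sheaves modulo torsion}
\label{subsec:mer}

We refer to \cite{GR} for the basic properties of coherent analytic sheaves.
In this subsection, $X$ denotes a reduced and irreducible compact complex
space. The category $\Coh(X)$ is then noetherian. A coherent sheaf is
\emph{torsion} if its support is not the whole of $X$; equivalently, if it
vanishes on some non-empty open subset. The torsion sheaves form a Serre
subcategory, and we denote the quotient category by $\Mer(X)$.

Every morphism $\cF \to \cG$ in $\Mer(X)$ is represented by a \emph{roof}
\[ \cF \longleftarrow \cH \longrightarrow \cG \]
in $\Coh(X)$ whose left arrow has torsion kernel and cokernel. So it defines
a morphism of sheaves outside a proper analytic subset. A finite diagram in
$\Mer(X)$ is commutative (resp.~has exact rows) if and only if the resulting
diagram of sheaves has this property over some non-empty open subset.

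\begin{lemma}\label{lem:mer}

\begin{enumerate}

\item[{\rm (i)}] We have $\hd(\Coh(X)) \geq \hd(\Mer(X))$.

\item[{\rm (ii)}] Up to equivalence, $\Mer(X)$ depends only on the
bimeromorphic class of $X$.

\end{enumerate}

\end{lemma}

\begin{proof}
(i) We check the assumption of Proposition \ref{prop:lifting}. Let
$\cG \subset \cF$ be coherent sheaves with $\cG$ torsion, and let $\cI$ be
the annihilator of $\cG$. Each quotient $\cF/\cI^m \cF$ is torsion. The
supports of the coherent sheaves $\cG \cap \cI^m \cF$ form a decreasing
sequence of closed subsets, whose intersection is empty by the Artin--Rees
lemma. Since $X$ is compact, we get $\cG \cap \cI^m \cF = 0$ for $m \gg 0$.
Thus, $\cG$ embeds in $\cF/\cI^m \cF$.

(ii) Using the graph of a bimeromorphic map, we reduce to the case of a
proper modification $f : X' \to X$. The functors $f^*$ and $f_*$ preserve
coherence, the latter by Grauert's theorem. Over a non-empty open subset of
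$X$ above which $f$ is an isomorphism, they are exact and the two adjunction
morphisms are invertible. So they induce mutually quasi-inverse functors
between $\Mer(X)$ and $\Mer(X')$.
\end{proof}

\begin{lemma}\label{lem:product}
Let $X$ and $T$ be compact connected complex manifolds, and
$p : X \times T \to X$ the projection. Then the exact functor
$p^* : \Mer(X) \to \Mer(X \times T)$ is injective on $\Ext^i$ for all
$i \geq 0$.
\end{lemma}

\begin{proof}
The case $i = 0$ is clear. Let $\xi$ be an $i$-extension in $\Mer(X)$, where
$i \geq 1$, and consider a trivialization of $p^* \xi$. Represent all of its
arrows by roofs. For the arrows of $p^*\xi$ and of the trivial extension, we
choose roofs that are pulled back from $X$. There is a non-empty open subset
$\Omega \subset X \times T$ over which all the sheaves involved are locally
free, the left arrows of the roofs are invertible, and the resulting diagram
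is commutative with exact rows.

Choose $t \in T$ such that $X \times \{ t \}$ meets $\Omega$, and restrict
all the roofs to $X \times \{ t \}$. Their left arrows remain invertible
over $\Omega \cap (X \times \{ t \})$, so we obtain a commutative diagram in
$\Mer(X)$. Its rows are exact, because a bounded exact complex of locally
free sheaves is locally split. This diagram is a trivialization of $\xi$.
\end{proof}

\subsection{Representations of finitely generated groups}
\label{subsec:rep}

For a field extension $L/\bC$, we denote by $\rep_L(\Gamma)$ the category of
finite-dimensional representations of $\Gamma$ over $L$.

\begin{lemma}\label{lem:scalars}
If $\Gamma$ is finitely generated, then extension of scalars
$\rep(\Gamma) \to \rep_L(\Gamma)$ is injective on $\Ext^i$ for all $i \geq 0$.
\end{lemma}

\begin{proof}
Again, we may assume that $i \geq 1$. Let $\xi$ be an $i$-extension in
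$\rep(\Gamma)$, and consider a trivialization of $L \otimes \xi$. Choose
bases of all the representations occurring in it, using bases defined over
$\bC$ for the terms of $L \otimes \xi$ and of the trivial extension. The
diagram is then described by finitely many matrices: those of its arrows,
and those of a finite symmetric set of generators of $\Gamma$.

Let $\Lambda \subset L$ be the $\bC$-algebra generated by the entries of
these matrices and the inverses of their non-zero minors. By the
Nullstellensatz, there is a homomorphism of $\bC$-algebras
$\Lambda \to \bC$. It preserves all identities between the matrices, as well
as their ranks. So it transforms the diagram into a trivialization of $\xi$.
\end{proof}

Next, consider the ring $R := \bZ[t,t^{-1},(1+t)^{-1}]$ and the group
\[ \Gamma_0 := R \rtimes \bZ^2, \]
where $(a,b) \in \bZ^2$ acts on the additive group of $R$ as multiplication
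by $t^a (1+t)^b$. Baumslag proved in \cite{Baumslag} that $\Gamma_0$ is
finitely presented. The homology of such metabelian groups is studied in
\cite{BD}; we need cohomology classes that come from finite-dimensional
representations.

\begin{proposition}\label{prop:baumslag}
The vector space $\Ext^i_{\rep(\Gamma_0)}(\bC,\bC)$ has uncountable
dimension for every $i \geq 3$.
\end{proposition}

\begin{proof}
Let $z \in \bC \setminus \{ 0, -1 \}$. Define a character of $\Gamma_0$ by
$\chi_z(f,a,b) := z^a (1+z)^b$. The representation
\[ (f,a,b) \longmapsto
\begin{pmatrix} z^a (1+z)^b & f(z) \\ 0 & 1 \end{pmatrix} \]
yields an extension $\eta_z$ of the trivial representation by $\chi_z$. The
class of its restriction to $R$ is, up to a sign, the evaluation map
\[ e_z \in \Hom(R,\bC) = H^1(R,\bC), \quad e_z(f) := f(z). \]
The $e_z$ are linearly independent, as one sees by restricting them to
$\bZ[t]$.

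Fix $i \geq 3$. For $\lambda \in \bC$, write
\begin{equation}\label{eqn:poly}
1 + u(u-1)(u^{i-2} + \lambda) = \prod_{j=1}^i (u + z_j).
\end{equation}
The roots of this polynomial form the fiber over $-\lambda$ of the
non-constant rational function $u^{i-2} + 1/(u(u-1))$. So $z_1, \ldots, z_i$
are distinct for all but finitely many $\lambda$; we discard the exceptional
values. Setting $u = 0$ and $u = 1$ in (\ref{eqn:poly}) gives
$\prod_j z_j = \prod_j (1 + z_j) = 1$. Thus, $z_j \neq 0, -1$ for all $j$,
and $\chi_{z_1} \cdots \chi_{z_i}$ is the trivial character. We may therefore
splice the extensions $\eta_{z_j} \otimes \chi_{z_1} \cdots \chi_{z_{j-1}}$
for $j = 1, \ldots, i$, and obtain a class
\[ \xi_{\lambda} \in \Ext^i_{\rep(\Gamma_0)}(\bC,\bC). \]

All the characters $\chi_z$ are trivial on $R$. Hence the image of
$\xi_{\lambda}$ in $H^i(R,\bC)$ is the cup product
$\pm \, e_{z_1} \cup \cdots \cup e_{z_i}$. As the abelian group $R$ is
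torsion-free, we have $H_i(R,\bZ) = \bigwedge^i R$ (see
\cite[Thm.~V.6.4]{Brown}), and the cup product map
$\bigwedge^i_{\bC} \Hom(R,\bC) \to H^i(R,\bC)$ is injective. Distinct values
of $\lambda$ give distinct sets $\{ z_1, \ldots, z_i \}$. So the classes
$\xi_{\lambda}$ are linearly independent.
\end{proof}

\section{Twistor spaces of conformally flat manifolds}
\label{sec:twistor}

\subsection{Right-angled families of balls}
\label{subsec:balls}

Let $\bS := \bR^6 \cup \{ \infty \}$ be the conformal sphere of dimension
$6$. A \emph{M\"obius transformation} of $\bS$ is a product of inversions in
hyperspheres. By a \emph{ball}, we mean the image of an open Euclidean ball
under a M\"obius transformation; for example, open half-spaces are balls.
Closures and boundaries are taken in $\bS$.

\begin{definition}\label{def:right}
Two balls are \emph{orthogonal} if their boundaries meet at a right angle,
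and \emph{tangent} if their closures have exactly one common point. A family
of balls is \emph{right-angled} if any two distinct members are orthogonal,
or tangent, or have disjoint closures.
\end{definition}

The family in the next lemma comes from a cusp of the right-angled
hyperbolic polytope of dimension $7$ described in \cite{PV}. We verify its
properties directly.

\begin{lemma}\label{lem:cover}
There is a locally finite right-angled family of Euclidean balls of radius
at most $1$ in $\bR^6$, whose closures cover $\bR^6$.
\end{lemma}

\begin{proof}
Take the \emph{large} balls, of radius $1$, centered at the points of $\bZ^6$
with even sum of coordinates; and the \emph{small} balls, of radius $1/2$,
centered at the points having one coordinate in $\bZ$ and five coordinates
in $\frac{1}{2} + \bZ$. The squared distance between two distinct centers is
\[ \begin{cases}
2 \text{ or at least } 4 & \text{for two large balls,} \\
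5/4 \text{ or at least } 9/4 & \text{for a large and a small ball,} \\
1/2 \text{ or at least } 1 & \text{for two small balls.}
\end{cases} \]
In terms of the radii $r, r'$, the two numbers on each line are
$r^2 + r'^2$ and $(r + r')^2$. So the family is right-angled.

Let $x \in \bR^6$, and let $u_j$ be the distance from $x_j$ to $\bZ$. After
permuting the coordinates, we have $1/2 \geq u_1 \geq \cdots \geq u_6 \geq 0$.
Set
\[ a := u_1, \quad b := u_6, \quad s := u_1^2 + \cdots + u_6^2, \quad
t := u_1 + \cdots + u_5. \]
Round $x_2, \ldots, x_6$ to nearest integers, and move $x_1$ to an adjacent
integer so as to get an even sum. This gives the center of a large ball, at
squared distance at most $s + 1 - 2a$ from $x$. Likewise, rounding
$x_1, \ldots, x_5$ to $\frac{1}{2} + \bZ$ and $x_6$ to $\bZ$ gives the center
of a small ball, at squared distance $s - t + 5/4$.

Assume that $x$ lies in none of the closed balls. Then $s > 2a$ and
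$t < s + 1$; in particular, $a > 0$. Since $b \leq u_j \leq a$, we have
$u_j^2 \leq (a + b) u_j - ab$. Summing over $j \leq 5$ yields
\[ s \leq (a + b) t - 5ab + b^2 < (a + b)(s + 1) - 5ab + b^2. \]
As $a + b \leq 1$, it follows that
\[ 2a (1 - a - b) \leq s (1 - a - b) < a + b - 5ab + b^2. \]
The inequality between the outer terms reads $(a - b)(1 - 2a + b) < 0$. This
is impossible, since $0 \leq b \leq a \leq 1/2$.
\end{proof}

Given a finite family of balls $\fB$ and $x \in \bS$, we denote by $\fB_x$
the set of those $B \in \fB$ such that $x \in \partial B$. If the members of
$\fB_x$ are pairwise orthogonal, then some M\"obius transformation takes $x$
to $0$ and these balls to the half-spaces
\begin{equation}\label{eqn:orthant}
\{ x_1 < 0 \}, \ldots, \{ x_k < 0 \}, \quad \text{where } k \leq 6.
\end{equation}
Indeed, after sending $x$ to $\infty$, their boundaries become pairwise
orthogonal hyperplanes. These have a common point in $\bR^6$, and we apply
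an inversion centered at that point, followed by an isometry.

\begin{lemma}\label{lem:chamber}
Let $K \subset \bR^6$ be a compact connected polyhedron. There exist a finite
right-angled family $\fB$ and a connected component $C$ of
$\bS \setminus \bigcup_{B \in \fB} B$ with the following properties:

\begin{enumerate}

\item[{\rm (i)}] For any $x \in C$, the members of $\fB_x$ are pairwise
orthogonal.

\item[{\rm (ii)}] The set $N := \{ x \in C \mid \fB_x = \emptyset \}$ is
a connected open neighborhood of $K$ in $\bS$.

\item[{\rm (iii)}] $K$ is a retract of $C$.

\end{enumerate}

\end{lemma}

\begin{proof}
Let $d$ be the Euclidean distance to $K$. Since $K$ is a neighborhood
retract, it is a retract of $\{ d \leq 3 \delta \}$ for some $\delta > 0$.
Rescale the family of Lemma \ref{lem:cover} by $\delta$, and let $\fB'$
consist of those balls whose closure meets $\Sigma := \{ d = 3 \delta \}$.
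Then $\fB'$ is finite and right-angled. The closures of its members cover
$\Sigma$ and do not meet $K$.

We enlarge $\fB'$ in order to isolate its points of tangency. Let
$p_1, \ldots, p_m$ be those points of tangency of two members of $\fB'$ that
lie in no member of $\fB'$. Choose pairwise disjoint neighborhoods
$W_1, \ldots, W_m$ of these points that do not meet $K$. Fix $\nu$, and send
$p_{\nu}$ to $\infty$ by a M\"obius transformation. The balls of $\fB'$
having $p_{\nu}$ on their boundary become half-spaces, any two of which are
orthogonal or have disjoint closures in $\bR^6$. The other balls of $\fB'$
become bounded. In suitable orthonormal coordinates, the complement in
$\bR^6$ of these half-spaces is a product of closed intervals
$I_1 \times \cdots \times I_6$. Add the half-space $\{ x_j > \rho \}$ whenever
$I_j$ is unbounded above, and $\{ x_j < - \rho \}$ whenever $I_j$ is
unbounded below. For $\rho \gg 0$, the closures of the new balls lie in
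$W_{\nu}$ and do not meet the closures of the bounded balls. Moreover, each
new half-space is orthogonal to, or tangent at $p_{\nu}$ to, each of the
other half-spaces.

Doing this for all $\nu$, we obtain a finite right-angled family $\fB$. Let
$F$ be the complement of its union. Every point of tangency that lies in $F$
is one of the $p_{\nu}$. Also, $p_{\nu}$ is isolated in $F$, since in the
above coordinates the complement of the old and new half-spaces in $\bR^6$
is bounded.

The polyhedron $K$ meets the closure of no member of $\fB$, and hence lies
in the interior of $F$. Let $C$ be the connected component of $F$ containing
$K$. It contains no isolated point of $F$, which proves (i). By
(\ref{eqn:orthant}), the set $F$ looks like an orthant near every point of
$C$. Thus, $C$ is open in $F$ and is a compact connected manifold with
corners. Its interior is $N$, which is therefore connected and dense in $C$.
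This proves (ii). Finally, $N$ contains $K$ and does not meet $\Sigma$. So
$N \subset \{ d < 3 \delta \}$ and $C \subset \{ d \leq 3 \delta \}$, which
proves (iii).
\end{proof}

\subsection{Conformally flat manifolds}
\label{subsec:mobius}

Let $G$ be the group of orientation-preserving M\"obius transformations of
$\bS$. A \emph{M\"obius manifold} is a manifold equipped with a maximal
atlas with values in $\bS$, whose transition maps are locally given by
elements of $G$. By Liouville's theorem, this is the same as an oriented
conformally flat manifold of dimension $6$.

\begin{proposition}\label{prop:mobius}
Let $K \subset \bR^6$ be a compact connected polyhedron. There exist a
compact connected M\"obius manifold $M$, a chart identifying an open subset
of $M$ with a connected open neighborhood $N$ of $K$ in $\bS$, and a
continuous retraction $M \to K$.
\end{proposition}

\begin{proof}
Take $\fB$, $C$ and $N$ as in Lemma \ref{lem:chamber}. We glue copies of $C$
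along their faces, as in \cite{Davis}. Let $A$ be the vector space over
$\bZ/2\bZ$ with basis $\fB$. Denote by $|a| \in \bZ/2\bZ$ the sum of the
coordinates of $a \in A$, and by $A_x$ the span of $\fB_x$. Let $M'$ be the
quotient of $C \times A$ by the relation
\[ (x,a) \sim (x,a') \quad \text{if} \quad a - a' \in A_x. \]
We have $A_y \subset A_x$ for $y$ near $x$. So this equivalence relation is
closed, and $M'$ is a compact Hausdorff space.

Let $x \in C$. The inversions in the boundaries of the balls of $\fB_x$
commute, and hence define an action $b \mapsto w_b$ of $A_x$ on $\bS$. In the
coordinates of (\ref{eqn:orthant}), it is the action by sign changes of
$x_1, \ldots, x_k$. Let $O_x$ be a ball centered at $0$ in these coordinates,
so small that it meets the closure of no member of $\fB \setminus \fB_x$.
Then $C \cap O_x$ meets each orbit of $A_x$ in $O_x$ exactly once, and the
stabilizer of $y \in C \cap O_x$ is $A_y$. Fix an inversion $\tau$. For any
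$a \in A$, the formula
\[ \varphi_{x,a}([y, a + b]) := \tau^{|a|} w_b(y)
\qquad (y \in C \cap O_x, \ b \in A_x) \]
thus defines a homeomorphism from an open neighborhood of $[x,a]$ in $M'$
onto $\tau^{|a|}(O_x)$.

If $[y,c]$ lies in the domain of $\varphi_{x,a}$, then near this point
we have
\[ \varphi_{x,a} = \tau^{|a|} \, w_{c - a} \, \tau^{|c|} \circ \varphi_{y,c}. \]
The transformation $\tau^{|a|} w_{c-a} \tau^{|c|}$ is a product of an even
number of inversions, so it lies in $G$. Hence these charts make $M'$ a
M\"obius manifold. The image of $N \times \{ 0 \}$ is open in $M'$, and its
projection to $N$ is a chart. We take for $M$ the connected component of $M'$
containing this image. The desired retraction is the projection $M \to C$
followed by a retraction $C \to K$.
\end{proof}

\subsection{The twistor fibration}
\label{subsec:fibration}

We recall the twistor space of $\bS$ (see e.g.~\cite[Sec.~7]{BSV}). There
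are a smooth complex quadric $Y \subset \bP^7$, an action of $G$ on $Y$ by
holomorphic automorphisms, and a $G$-equivariant, locally trivial
$C^{\infty}$ fibration
\[ \pi : Y \longrightarrow \bS \]
whose fibers are linear subspaces of dimension $3$ of $\bP^7$. To describe
it, view $\bS$ as the set of isotropic lines in $\bR^{7,1}$. Then $Y$ is one
of the two families of maximal isotropic subspaces of
$\bR^{7,1} \otimes \bC$, which is a quadric by triality, and $\pi$ sends such
a subspace to the unique real line that it contains.

Fix a fiber $P$ of $\pi$. We may choose homogeneous coordinates $[u:v]$,
where $u, v \in \bC^4$, such that
\[ Y = \{ u \cdot v = 0 \}, \quad P = \{ v = 0 \}; \]
here $u \cdot v := \sum_j u_j v_j$. Let $\| \cdot \|$ be the maximum norm.
The open sets
\[ Y_{\varepsilon} := \{ [u:v] \in Y \mid \| v \| < \varepsilon \| u \| \}
\qquad (\varepsilon > 0) \]
are connected and form a basis of neighborhoods of $P$. We will show that
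coherent sheaves on $Y_{\varepsilon}$ are meromorphically trivial. This is an
analytic counterpart of algebraization results for formal vector bundles,
such as those of \cite{Faltings}.

\begin{lemma}\label{lem:polynomial}
For any $k \in \bZ$, every holomorphic section of $\cO(k)$ over
$Y_{\varepsilon}$ is given by a homogeneous polynomial of degree $k$ in
$u,v$.
\end{lemma}

\begin{proof}
Let $\cJ \subset \cO_Y$ be the ideal of $P$, and $\bC[v]_j$ the space of forms
of degree $j$ in $v$. The conormal bundle $\cJ/\cJ^2$ is the quotient of
$\bC[v]_1 \otimes \cO_P(-1)$ by the line subbundle $\cO_P(-2)$ defined by
$u \cdot v$. Taking symmetric powers, we obtain exact sequences
\[ 0 \to \bC[v]_{j-1} \otimes \cO_P(k - j - 1) \to
\bC[v]_j \otimes \cO_P(k - j) \to (\cJ^j/\cJ^{j+1})(k) \to 0 \]
for all $j \geq 0$. Line bundles on $P \cong \bP^3$ have no cohomology in
degree $1$. So every section of $(\cJ^j/\cJ^{j+1})(k)$ comes from a
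polynomial of bidegree $(k-j,j)$, and is zero if $j > k$.

Given a section of $\cO(k)$ over $Y_{\varepsilon}$, we may thus subtract a
polynomial so that the difference is a section of $\cJ^j(k)$ for all $j$.
This difference vanishes near $P$, and hence on $Y_{\varepsilon}$.
\end{proof}

The main analytic input is Siu's extension theorem for ring domains
(see \cite{Siu69}, and also \cite{Siu74}):

\begin{theorem}\label{thm:siu}
Let $D \subset \bC^d$ be an open polydisc, let $0 < a < b$, and let $\cG$ be
a coherent analytic sheaf on
$D \times \{ u \in \bC^m \mid a < \| u \| < b \}$. Assume that the restriction
map $\cG(\Omega) \to \cG(\Omega \setminus Z)$ is bijective for every open
subset $\Omega$ and every analytic subset $Z \subset \Omega$ of dimension at
most $d + 1$. Then $\cG$ extends to a coherent analytic sheaf on
$D \times \{ u \in \bC^m \mid \| u \| < b \}$.
\end{theorem}

In the language of absolute gap sheaves, the assumption reads
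$\cG^{[d+1]} = \cG$. We will also use two standard properties of a reflexive
coherent sheaf on a complex manifold: it is locally free outside an analytic
subset of codimension at least $2$, and its local sections extend uniquely
across any such subset.

\begin{lemma}\label{lem:sections}
Let $\cF$ be a reflexive coherent sheaf of rank $r$ on $Y_{\varepsilon}$.
There exist integers $k_1, \ldots, k_r$ and a morphism
$\bigoplus_j \cO(-k_j) \to \cF$ on $Y_{\varepsilon}$ which is an isomorphism
over a non-empty open subset.
\end{lemma}

\begin{proof}
Consider the ring domain
\[ H := \{ (u,v) \in \bC^8 \mid 1 < \| u \| < 2, \ \| v \| < \varepsilon \} \]
and its closed submanifold $\hat{Y} := H \cap \{ u \cdot v = 0 \}$, of
dimension $7$. Then $\hat{Y}$ is an open subset of the tautological
$\bC^*$-bundle over $Y_{\varepsilon}$, and meets every fiber in a non-empty
annulus centered at the origin. Let $q : \hat{Y} \to Y_{\varepsilon}$ be the
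projection.

Since $q$ is a submersion, $q^* \cF$ is reflexive. So its local sections
extend uniquely across analytic subsets of $\hat{Y}$ of dimension at most $5$.
Viewed as a coherent sheaf on $H$, it therefore satisfies the assumption of
Theorem \ref{thm:siu}, with $D = \{ \| v \| < \varepsilon \}$ and $d = 4$.
Hence it extends coherently to a polydisc. By Cartan's Theorem A, it follows
that $q^* \cF$ is generated by its global sections.

Let $Y' \subset Y_{\varepsilon}$ be the open subset where $\cF$ is locally
free. For $s \in H^0(\hat{Y}, q^* \cF)$, $k \in \bZ$ and
$\zeta \in q^{-1}(Y')$, define a vector in the fiber of $\cF$ at $q(\zeta)$ by
\[ s_k(\zeta) := \int_{|\lambda| = 1} \lambda^{-k} s(\lambda \zeta) \,
d\mu(\lambda), \]
where $\mu$ is the normalized Haar measure. Then $s_k$ is holomorphic, and
its restriction to each annulus is the term of degree $k$ in the Laurent
expansion of $s$. So $s_k$ is a section of $\cF(k)$ over $Y'$. By
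reflexivity, it extends to $Y_{\varepsilon}$.

Fix $\zeta \in q^{-1}(Y')$. The vectors $s(\zeta)$ span the fiber of $\cF$ at
$q(\zeta)$, and $s(\zeta) = \sum_k s_k(\zeta)$. As this fiber is
finite-dimensional, it is also spanned by the vectors $s_k(\zeta)$. Choosing
$r$ of them that form a basis yields the desired morphism.
\end{proof}

Denote by $\cM$ the sheaf of meromorphic functions on $Y$, and by $L$ the
field of rational functions on $Y$.

\begin{proposition}\label{prop:local}
Let $N \subset \bS$ be a non-empty connected open subset, and
$U := \pi^{-1}(N)$.

\begin{enumerate}

\item[{\rm (i)}] We have $\cM(U) = L$.

\item[{\rm (ii)}] For any coherent sheaf $\cF$ of rank $r$ on $U$, the sheaf
$\pi_*(\cF \otimes_{\cO} \cM)$ is a local system of $L$-vector spaces of
dimension $r$ on $N$.

\end{enumerate}

\end{proposition}

\begin{proof}
Note that $U$ is connected. Let $x \in N$, take $P = \pi^{-1}(x)$, and choose
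$\varepsilon$ such that $Y_{\varepsilon} \subset U$.

(i) Let $f \in \cM(U)$. The holomorphic germs $g$ such that $gf$ is
holomorphic form an invertible sheaf of ideals $\cI$. By Lemma
\ref{lem:sections}, some twist $\cI(k)$ has a non-zero section $g$ over
$Y_{\varepsilon}$. Both $g$ and $gf$ are polynomials by Lemma
\ref{lem:polynomial}. So $f$ agrees with a rational function on
$Y_{\varepsilon}$, and hence on $U$.

(ii) Consider a morphism of coherent sheaves on $Y_{\varepsilon}$ which is an
isomorphism over a non-empty open subset. The stalks of its kernel and
cokernel are torsion modules, so it becomes an isomorphism after tensoring
with $\cM$. This applies to the map from $\cF$ to its double dual $\cF^{**}$,
and to the morphism that Lemma \ref{lem:sections} provides for $\cF^{**}$.
Since $\cO(k) \otimes \cM \cong \cM$ for all $k$, we obtain an isomorphism of
$\cM$-modules $\cF \otimes \cM \cong \cM^r$ over $Y_{\varepsilon}$.

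As $\pi$ is proper, $Y_{\varepsilon}$ contains the preimage of a neighborhood
of $x$. Over this neighborhood, we have
$\pi_*(\cF \otimes \cM) \cong (\pi_* \cM)^r$. Finally, $\pi_* \cM$ is the
constant sheaf with value $L$, by (i).
\end{proof}

\subsection{The monodromy functor}
\label{subsec:monodromy}

Let $M$ be a compact connected M\"obius manifold, with charts
$\varphi_{\alpha} : M_{\alpha} \to \bS$. An element of $G$ is determined by
its restriction to any non-empty open subset of $\bS$. So the transition maps
define a locally constant cocycle with values in $G$, which we use to glue
the open subsets $\pi^{-1}(\varphi_{\alpha}(M_{\alpha}))$ of $Y$. The result
is the \emph{twistor space} $X$ of $M$. It is a complex manifold of dimension
$6$, equipped with a locally trivial fibration $X \to M$ with fiber $\bP^3$,
that we still denote by $\pi$. In particular, $X$ is compact and connected.

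\begin{theorem}\label{thm:monodromy}
Let $\Gamma$ be a finitely presented group. There exist a compact connected
complex manifold $X$ of dimension $6$, an epimorphism $\pi_1(X) \to \Gamma$,
and an exact functor
\[ \Phi : \Mer(X) \longrightarrow \rep_L(\Gamma) \]
such that $\Phi(\cE_V) \cong L \otimes_{\bC} V$, naturally in
$V \in \rep(\Gamma)$.
\end{theorem}

\begin{proof}
Choose a finite connected simplicial complex $K$ of dimension at most $2$
with fundamental group $\Gamma$. Placing its vertices in general position,
we realize it as a polyhedron in $\bR^6$. Let $M$ and $N$ be as in Proposition
\ref{prop:mobius}, and let $X$ be the twistor space of $M$. The composition
$X \to M \to K$ is surjective on fundamental groups, since the first map is a
fibration with connected fibers and the second one is a retraction. For
$V \in \rep(\Gamma)$, let $\cV$ be the pull-back to $M$ of the corresponding
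local system on $K$. Then $\cE_V = \cO_X \otimes_{\bC} \pi^{-1} \cV$.

The preimage $U$ of $N$ in $X$ is identified with the preimage of $N$ in $Y$.
For $\cF \in \Coh(X)$, Proposition \ref{prop:local} thus shows that
$\pi_*(\cF|_U \otimes \cM)$ is a local system on $N$. We define $\Phi(\cF)$ as
the monodromy representation of its restriction to $K$.

The functor $\Phi$ is left exact on $\Coh(X)$, because $\cM$ is flat over
$\cO$ and $\pi_*$ is left exact. Moreover, the dimension of $\Phi(\cF)$ over
$L$ is the rank of $\cF$, which is additive in short exact sequences. So
$\Phi$ is exact and vanishes on torsion sheaves. Hence it factors through an
exact functor on $\Mer(X)$.

It remains to compute $\Phi(\cE_V)$. There is a natural map of local systems
\[ L \otimes_{\bC} \cV|_N \longrightarrow \pi_*(\cE_V|_U \otimes \cM). \]
By Proposition \ref{prop:local} (i), it is an isomorphism over every open
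subset on which $\cV$ is constant, and hence over $N$. Since the restriction
of $\cV$ to $K$ has monodromy $V$, we get
$\Phi(\cE_V) \cong L \otimes_{\bC} V$.
\end{proof}

\begin{proof}[Proof of the main theorem]
Let $X_0$ be the manifold of Theorem \ref{thm:monodromy}, and
$X := X_0 \times \bP^{n-6}$, so that $\pi_1(X) = \pi_1(X_0)$. The composition
\[ \rep(\Gamma) \longrightarrow \Mer(X_0)
\stackrel{\Phi}{\longrightarrow} \rep_L(\Gamma) \]
is isomorphic to extension of scalars. By Lemma \ref{lem:scalars}, the first
functor is therefore injective on all extension groups. In view of Lemma
\ref{lem:product}, the same holds for the composition
\begin{equation}\label{eqn:final}
\rep(\Gamma) \longrightarrow \Coh(X) \longrightarrow \Mer(X).
\end{equation}
This implies (i).

Now take $\Gamma = \Gamma_0$. The bundle associated with the trivial
representation is $\cO_X$, so (ii) follows from (i) and Proposition
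\ref{prop:baumslag}. Using (\ref{eqn:final}), we also get
$\hd(\Mer(X)) = \infty$. If $X'$ is bimeromorphic to $X$, then Lemma
\ref{lem:mer} yields
\[ \hd(\Coh(X')) \geq \hd(\Mer(X')) = \hd(\Mer(X)) = \infty, \]
which is (iii).
\end{proof}

\begin{remark}\label{rem:final}
(i) For any compact complex manifold $X$, the subcategory $\Coh(X)$ of the
category of $\cO_X$-modules is closed under extensions. Hence the map
$\Ext^i_{\Coh(X)}(\cF,\cG) \to \Ext^i_{\cO_X}(\cF,\cG)$ is bijective for
$i \leq 1$ and injective for $i = 2$. So the Yoneda groups of degree at most
$2$ are always finite-dimensional.

\smallskip

\noindent
(ii) The argument does not apply to twistor spaces of conformally flat
$4$-manifolds, which are threefolds. Their fibers are modelled on lines in
$\bP^3$, and the ring domain in the proof of Lemma \ref{lem:sections} would
be replaced by one of dimension $4$ with $d = 2$. Theorem \ref{thm:siu} would
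then require sections to extend across hypersurfaces. Thus, our method leaves
open the finiteness of $\hd(\Coh(X))$ in dimensions $3$, $4$ and $5$. It also
gives no information on K\"ahler manifolds.
\end{remark}

\end{document}
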